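\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scriptL}{\mathcal{L}}
\newcommand{\scriptB}{\mathcal{B}}
\newcommand{\scriptM}{\mathcal{M}}
\newcommand{\scriptQ}{\mathcal{Q}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The X-ray transform restricted to well-spaced lines]{Uniform estimates for the X-ray transform restricted to well-spaced lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

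\begin{abstract}
We prove the Kakeya inequality at the critical exponent $d/(d-1)$, with a logarithmic loss, for well-spaced tubes in every dimension $d$. From it we deduce the sharp Szemer\'edi--Trotter bound for such tubes, for all large multiplicities, and for all multiplicities above the mean if the family is dense enough. Guth, Solomon, and Wang had obtained bounds of this kind for $d\le 3$. The Kakeya inequality also holds for the curved tubes of any real-analytic positive-definite phase.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $d\ge2$ and $m=d-1$. We identify a pair $\ell=(u,y)\in\R^m\times\R^m$, $|u|\le1$, with the graph in $\R^d$ of $\ell(s)=y+su$. The X-ray transform at scale $\delta$ is
$$
X_\delta f(\ell)=\frac1{|T_\ell|}\int_{T_\ell}f,\qquad T_\ell=\{(s,x):0\le s\le1,\ |x-\ell(s)|\le\delta\}.
$$
The central question about this operator is the Kakeya maximal conjecture. In dual form, it asserts that
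\begin{equation}\label{E:Kakeya}
\int\Bigl(\sum_{\ell\in\scriptL}\chi_{T_\ell}\Bigr)^{\frac d{d-1}}\le C_\eps\delta^{-\eps}\sum_{\ell\in\scriptL}|T_\ell|
\end{equation}
whenever the lines in $\scriptL$ have $\delta$-separated directions.

Dendrinos and Stovall \cite{DS} proved nearly optimal mixed-norm estimates for the X-ray transform with directions confined to a polynomial curve, with constants that are uniform over curves of a given degree. Their argument iterates the incidence relation and bounds a Jacobian determinant from below. It relies on the set of directions being one-dimensional.

Here we look for uniform estimates under a restriction of another kind. The lines need not have any algebraic structure, and their directions may be spread over all of the unit ball, but we require them to be well spaced. We show that \eqref{E:Kakeya} then holds in every dimension. Our proof also rests on a lower bound for a determinant. This determinant has one row for each line, and we estimate it by continuing the variable $s$ into the upper half-plane.

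\section{Background and statement of results}\label{S:Background}

\begin{definition}
Let $1\le V\le W$. A finite set $\scriptL$ of lines is \emph{$(V,W)$-spaced} if any two distinct lines $\ell=(u,y)$, $\ell'=(u',y')$ in $\scriptL$ satisfy
$$
|u-u'|\ge V^{-1}\qquad\text{or}\qquad\min_{0\le s\le1}|\ell(s)-\ell'(s)|\ge W^{-1}.
$$
\end{definition}

For example, a $W^{-1}$-separated set of lines, viewed as a subset of $\R^{2m}$, is $(3W,3W)$-spaced. One may also take an arbitrary $V^{-1}$-separated set of directions and, in each direction, an arbitrary $W^{-1}$-separated set of parallel lines.

Given such a set and $0<\delta\le W^{-1}$, we write
$$
\mu=\sum_{\ell\in\scriptL}\chi_{T_\ell}
$$
for the multiplicity function. A bounded region has room for about $(VW)^m$ lines, in which case the mean value of $\mu$ is about $(VW\delta)^m$. The problem is to estimate the set on which $\mu$ is larger than this. The theorems of Guth, Solomon, and Wang \cite{GSW} in dimensions two and three suggest the following analogue of the Szemer\'edi--Trotter theorem.

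\begin{conjecture}\label{conjecture}
If $\scriptL$ is $(V,W)$-spaced, $\delta\le W^{-1}$, and $r\ge C_\eps\delta^{-\eps}\max\{1,VW\delta\}^{d-1}$, then
\begin{equation}\label{E:conj}
\delta^{-d}\,|\{\mu\ge r\}|\le C_\eps\delta^{-\eps}\,VW\,\#\scriptL\;r^{-\frac{d+1}{d-1}}.
\end{equation}
\end{conjecture}

The left side counts the $\delta$-balls that lie in $r$ tubes. When $V=W$ and $\#\scriptL\sim W^{2(d-1)}$, the right side is essentially $(\#\scriptL)^{\frac d{d-1}}r^{-\frac{d+1}{d-1}}$. Our first theorem is a bound at the Kakeya exponent.

\begin{theorem}\label{T:main}
Let $d\ge2$, let $\scriptL$ be $(V,W)$-spaced, and let $0<\delta\le W^{-1}$. Then
\begin{equation}\label{E:main}
\int_{\{\mu\ge C\max\{1,VW\delta\}^{d-1}\}}\mu^{\frac d{d-1}}\le C\log(2V)\,\delta^{d-1}\#\scriptL,
\end{equation}
where $C$ depends only on $d$. In particular, if $VW\delta\le1$, then \eqref{E:Kakeya} holds with $C'\log(2V)$ in place of $C_\eps\delta^{-\eps}$, where $C'$ depends only on $d$.
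\end{theorem}

Thus any $\delta^{-(d-1)}$ lines that are $\delta^{1/2}$-separated in $\R^{2m}$ have $\delta$-tubes whose union has measure at least $c(\log\frac1\delta)^{-(d-1)}$. Such a family may have only $\delta^{-(d-1)/2}$ directions, so a direct application of the Kakeya conjecture would give only about $\delta^{(d-1)/2}$. For the X-ray transform restricted to a set $\Theta$ of directions, we obtain the following bound, uniformly in $\Theta$.

\begin{corollary}\label{C:maximal}
Let $1\le V\le\delta^{-1/2}$, let $\Theta$ be a $V^{-1}$-separated subset of the unit ball of $\R^m$, and set $\scriptM f(u,y)=\sup_{|y'-y|\le V\delta}X_\delta|f|(u,y')$. Then for $\lambda>0$,
\begin{equation}\label{E:maximal}
V^{-m}\sum_{u\in\Theta}|\{y:\scriptM f(u,y)>\lambda\}|\le C_d\log^{d-1}(2V)\,\lambda^{-d}\|f\|_{L^d}^d.
\end{equation}
\end{corollary}

The same inequality with $V=\delta^{-1}$ would imply the Kakeya maximal conjecture. Our second theorem reaches the exponent in Conjecture~\ref{conjecture}.

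\begin{theorem}\label{T:incidence}
Let $d\ge2$, $j=\lfloor d/2\rfloor-1$, and $0<\eps\le\frac12$. Let $\scriptL$ be $(V,W)$-spaced, and let $0<\delta\le W^{-1}$. Then
\begin{equation}\label{E:incidence}
\int_{\{\mu\ge r_*\}}\mu^{\frac{d+1}{d-1}}\le C\log^2(2V)\,VW\delta^d\,\#\scriptL,\qquad r_*=C_0\max\{(VW\delta)^{d-1},V^{j+\eps}\},
\end{equation}
where $C$ and $C_0$ depend only on $d$ and $\eps$.
\end{theorem}

We always have $\mu\lesssim V^{d-1}$, and $j+\eps\le\frac{d-1}2$. Hence \eqref{E:conj} holds, with only a logarithmic loss, in the upper half of the range of possible multiplicities. If $W\delta\ge V^{-1/2}$, which for $V=W$ reads $W\ge\delta^{-2/3}$, then the first term in $r_*$ dominates, and \emph{Conjecture~\ref{conjecture} holds in full, in every dimension}. Proposition~\ref{P:optimality} shows that the bound is sharp apart from the logarithm. In this dense range we also obtain an estimate of Furstenberg type.

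\begin{corollary}\label{C:Furstenberg}
Let $\scriptL$ be $(V,W)$-spaced with $\#\scriptL\sim(VW)^{d-1}$, and suppose that $V^{-1/2}\le W\delta\le1$. If $|E\cap T_\ell|\ge\lambda|T_\ell|$ for each $\ell\in\scriptL$, then
$$
|E|\gtrsim\min\bigl\{\lambda,\ \lambda^{\frac{d+1}2}(VW\delta)^{\frac{d-1}2}\log^{-(d-1)}(2V)\bigr\}.
$$
\end{corollary}

We fall short of Conjecture~\ref{conjecture} when $d\ge4$ and $r<V^{j+\eps}$, where we have only the weaker exponent of Theorem~\ref{T:main}. We also do not prove the Kakeya conjecture, since the condition $V\le W$ is essential to the method.

Theorem~\ref{T:main} does not require the tubes to be straight. Let $\phi(s,x;\xi)$ be real-valued and real-analytic near the origin of $\R\times\R^m\times\R^m$. Assume that $\partial_\xi\phi(0)=0$ and that $\partial_x\partial_\xi\phi(0)$ is invertible. For small $\ell=(u,y)$ and $s$, define $\gamma_\ell(s)$ by
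$$
\partial_\xi\phi(s,\gamma_\ell(s);u)=y.
$$
We call $\phi$ \emph{positive-definite} if the matrix $\frac d{ds}\big|_{s=0}(\partial_\xi^2\phi)(s,\gamma_0(s);0)$ is definite. This is the usual condition for oscillatory integrals of H\"ormander type; see \cite{GHI}. Lines correspond to $\phi=x\cdot\xi-s|\xi|^2/2$.

\begin{theorem}\label{T:curved}
If $\phi$ is positive-definite, then there are $c,C>0$, depending only on $\phi$, with the following property. Let $W\ge1$, let $0<\delta\le c$, and let $\scriptL$ be a $W^{-1}$-separated subset of $\{|\ell|\le c\}$. Then the multiplicity function $\mu$ of the tubes $\{(s,x):|s|\le c,\ |x-\gamma_\ell(s)|\le\delta\}$, $\ell\in\scriptL$, satisfies \eqref{E:main} with $V=W$.
\end{theorem}

By contrast, the analogue of \eqref{E:Kakeya} for direction-separated curves is false in general, even for positive-definite phases \cite{BG,MS,Wisewell}.

The closest earlier work is \cite{GSW}. For families of full size, it establishes \eqref{E:conj} when $V=W$ and $d=2,3$, together with a version for unequal spacings in the plane; see also \cite{FGR}. In dimensions two and three, Theorem~\ref{T:incidence} gives a new proof of these bounds for $r\ge r_*$ and reduces the loss from $\delta^{-\eps}$ to $\log^2(2V)$. The proofs in \cite{GSW} use an $L^2$ estimate for the high frequencies of $\mu$. This becomes inefficient in higher dimensions, where each frequency is orthogonal to many directions. To the author's knowledge, Theorems~\ref{T:main} and~\ref{T:incidence} are new for every $d\ge4$. Well-spaced estimates in the plane are one of the starting points for the solution of the Furstenberg set problem by Ren and Wang \cite{RW}.

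For general direction-separated tubes, Wang and Zahl \cite{WZ} proved the Kakeya set conjecture in $\R^3$. Recent preprints treat the maximal conjecture in $\R^3$ \cite{OA3} and the set conjecture in $\R^4$ \cite{OA4}. Partial results in higher dimensions are in \cite{HRZ,KT,Zahl}, and mixed-norm estimates for the unrestricted X-ray transform are in \cite{Christ,Drury,Oberlin,Wolff}. None of these results is used below.

\subsection*{Outline of proof}
Section~\ref{S:Prelim} records the symmetries of the problem and the example that proves sharpness. In Section~\ref{S:Determinants} we attach to each line a vector that depends holomorphically on $s$, and we study the Gram determinant of these vectors. For real $s$, a cluster of $r$ lines makes the determinant smaller than $\exp(-cr^{d/(d-1)})$. For suitable complex $s$, the vectors become almost orthogonal wave packets, and the determinant is not small. Subharmonicity compares the two, and Theorem~\ref{T:main} follows in Section~\ref{S:Kakeya}. The scheme is modeled on Dvir's polynomial method \cite{Dvir} and the method of multiplicities \cite{DKSS}, with the upper half-plane playing the part of the hyperplane at infinity. The bound for a cluster is an interpolation determinant estimate of the type used by Bombieri and Pila \cite{BP}.

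In Section~\ref{S:Incidence} we prove Theorem~\ref{T:incidence} by combining this with the multilinear Kakeya inequality and the broad--narrow method of Bourgain and Guth \cite{BG}. As in \cite{GSW}, we thicken the rich balls and rescale thin tubes. Section~\ref{S:Curved} treats curved tubes.

\subsection*{Notation}
The expression $A\lesssim B$ stands for $A\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Constants depend only on $d$, except that they may also depend on $\eps$ in Section~\ref{S:Incidence} and on $\phi$ in Section~\ref{S:Curved}. We write $N=\#\scriptL$.

\section{Preliminary considerations}\label{S:Prelim}

We begin with two consequences of the definition.

\begin{lemma}\label{L:basic}
Let $\scriptL$ be $(V,W)$-spaced.

\emph{(i)} For each $s\in[0,1]$, the points $(Vu,W\ell(s))$, $\ell\in\scriptL$, are $1$-separated in $\R^{2m}$. Consequently, if $\rho\ge W^{-1}$, then $\ell(s)$ lies in a given ball of radius $\rho$ for $\lesssim(VW\rho)^m$ lines $\ell\in\scriptL$. In particular, $\mu\lesssim V^m$ when $\delta\le W^{-1}$.

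\emph{(ii)} Suppose that $1\le K\le V$ and that $|u-u_0|\le K^{-1}$ for all $(u,y)\in\scriptL$. Then the map $(s,x)\mapsto(s,K(x-su_0))$ takes $\scriptL$ to a $(V/K,W/K)$-spaced set, takes $\delta$-tubes to $K\delta$-tubes, and multiplies volume by $K^m$.
\end{lemma}

\begin{proof}
The separation in (i) is immediate. The lines to be counted give $1$-separated points in a product of balls of radii $V$ and $W\rho$. In (ii), the line $(u,y)$ is mapped to $(K(u-u_0),Ky)$.
\end{proof}

The next example is the standard grid, which appears in \cite{GSW} for $V=W$.

\begin{proposition}\label{P:optimality}
For $1\le V\le W\le\delta^{-1}$, there is a $(V,W)$-spaced set with $N\sim(VW)^m$ such that
$$
\delta^{-d}|\{\mu\ge r\}|\gtrsim VW\,N\,r^{-\frac{d+1}{d-1}}\qquad\text{whenever}\qquad C\max\{1,VW\delta\}^m\le r\le cV^m.
$$
\end{proposition}

\begin{proof}
Take all lines with $u\in V^{-1}\Z^m$, $|u|\le1$, and $y\in W^{-1}\Z^m$, $|y|\le2$. Let $H$ be an integer with $1\le H\le c\min\{V,(W\delta)^{-1}\}$. Consider the times $s=\frac{aV}{qW}\in[0,1]$, where $a/q$ is in lowest terms and $H\le q<2H$. There are $\gtrsim H^2W/V$ of them, and they are separated by $V/(4H^2W)\ge\delta$.

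At such a time, the line $(n_1/V,n_2/W)$ is at the point $(an_1+qn_2)/(qW)$. Let $x\in(qW)^{-1}\Z^m$ with $|x|\le1$. The lines through $(s,x)$ correspond to the vectors $n_1$ with $|n_1|\le V$ in one residue class modulo $q$, so there are $\gtrsim(V/H)^m$ of them. We have found $\gtrsim H^{m+2}W^{m+1}/V$ points that are $\delta$-separated. Near each one, $\mu\gtrsim(V/H)^m$ on a set of measure $\sim\delta^d$. It remains to choose $H\sim Vr^{-1/m}$.
\end{proof}

\section{Determinant estimates}\label{S:Determinants}

For vectors $v_1,\dots,v_N$ in a Hilbert space, let
$$
\Gr(v_i)=\det\bigl(\langle v_i,v_k\rangle\bigr)_{i,k}=\|v_1\wedge\dots\wedge v_N\|^2.
$$
We use three standard facts.
\begin{itemize}
\item[(G1)] The Gram determinant does not change if we apply one unitary operator to all of the vectors, or multiply any of them by a scalar of modulus one.
\item[(G2)] If the vectors are divided into groups, then their Gram determinant is at most the product of those of the groups (Fischer's inequality). In particular, it is at most $1$ if all $\|v_i\|\le1$.
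\item[(G3)] If the $v_i$ depend holomorphically on $\zeta\in\C$, then so does their wedge product, and hence $\log\Gr(v_i(\zeta))$ is subharmonic.
\end{itemize}

Fix a smooth $\chi\ge0$ on $\R^m$, supported in $\{|\xi|\le3\}$ and positive on $\{|\xi|\le2\}$, with $\|\chi\|_{L^2}=1$. For $L>0$ and $s\in\R$, set
\begin{equation}\label{E:def Delta}
\Delta(s)=\Gr\bigl(\chi(\xi)e^{-iL\xi\cdot\ell(s)}\bigr)_{\ell\in\scriptL}\in[0,1],
\end{equation}
where the Hilbert space is $L^2(\R^m,d\xi)$. The following is the key estimate of the article.

\begin{proposition}\label{P:Jensen}
There is a constant $A\ge1$ such that if $\scriptL$ is $(V,W)$-spaced and $L=A^2VW$, then
$$
\int_0^1\log\frac1{\Delta(s)}\,ds\lesssim N\log(2V).
$$
\end{proposition}

The proof uses the almost orthogonality of wave packets.

\begin{lemma}\label{L:packets}
Let $\scriptB$ be a bounded subset of the Schwartz space on $\R^m$ whose elements have $L^2$ norms bounded below. There are $A\ge1$ and $c>0$, depending only on $\scriptB$, such that the following holds. If $b>0$, $a_1,\dots,a_N\in\scriptB$, and the points $(\alpha_k,\beta_k)\in\R^{2m}$ are $A$-separated, then the functions
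$$
v_k(\xi)=e^{ib\beta_k\cdot\xi}a_k(b\xi-\alpha_k)
$$
satisfy $\Gr(v_k)\ge(cb^{-m})^N$.
\end{lemma}

\begin{proof}
Changing variables,
$$
b^m\langle v_k,v_l\rangle=\int e^{i(\beta_k-\beta_l)\cdot\eta}a_k(\eta-\alpha_k)\overline{a_l(\eta-\alpha_l)}\,d\eta.
$$
For $k=l$, this is at least some $2c>0$. By the rapid decay of the $a_k$ and integration by parts, its modulus is always at most $C_\scriptB(1+|\alpha_k-\alpha_l|+|\beta_k-\beta_l|)^{-2m-1}$. Thus the off-diagonal entries in any row have moduli summing to $O_\scriptB(A^{-2m-1})$. This is at most $c$ if $A$ is large, and then every eigenvalue of the Hermitian matrix $(b^m\langle v_k,v_l\rangle)$ is at least $c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Jensen}]
For $\ell=(u,y)\in\scriptL$ and $\zeta\in\C$, define
\begin{equation}\label{E:def v}
v_\ell(\zeta)(\xi)=\chi(\xi)\exp\Bigl(iL\bigl(\tfrac\zeta2|\xi-u|^2-y\cdot\xi\bigr)\Bigr),\qquad F(\zeta)=\log\Gr\bigl(v_\ell(\zeta)\bigr)_{\ell\in\scriptL}.
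\end{equation}
Each $v_\ell$ is an entire function with values in $L^2$, and $\|v_\ell(\zeta)\|\le1$ for $\im\zeta\ge0$. By (G2) and (G3), $F$ is subharmonic on $\C$ and $F\le0$ on the closed upper half-plane. It therefore lies below its Poisson integral:
\begin{equation}\label{E:Poisson}
F(s_0+it)\le\frac1\pi\int_\R\frac{t\,F(s)}{t^2+(s-s_0)^2}\,ds,\qquad s_0\in\R,\ t>0.
\end{equation}

Expanding the square in \eqref{E:def v}, we find that for real $s$ and $t$,
\begin{equation}\label{E:expand}
v_\ell(s+it)(\xi)=e^{iLs|\xi|^2/2}\,e^{iLs|u|^2/2}\cdot\chi(\xi)\,e^{-iL\xi\cdot\ell(s)}\,e^{-Lt|\xi-u|^2/2}.
\end{equation}
By (G1), the first two factors may be ignored. Taking $t=0$ gives $F(s)=\log\Delta(s)$.

Now take $t=V/W$ and $s=s_0\in[0,1]$, and put $b=AV$. Then $Lt=b^2$ and $L/b=AW$, so the remaining factors in \eqref{E:expand} have the form in Lemma~\ref{L:packets}, with
$$
(\alpha_\ell,\beta_\ell)=A\bigl(Vu,-W\ell(s_0)\bigr),\qquad a_\ell(\eta)=\chi(u+\eta/b)\,e^{-|\eta|^2/2}.
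$$
As $u$ ranges over the unit ball and $b$ over $[1,\infty)$, these amplitudes form a bounded set $\scriptB$ of Schwartz functions with $L^2$ norms bounded below. This set does not depend on $A$, and we let $A$ be the constant that the lemma provides for it. The points $(\alpha_\ell,\beta_\ell)$ are $A$-separated by Lemma~\ref{L:basic}. Hence
$$
-F(s_0+it)\le N\log(b^m/c)\lesssim N\log(2V).
$$
We insert this in \eqref{E:Poisson} and integrate over $s_0\in[0,1]$. Because $t\le1$, the integral of the Poisson kernel over these $s_0$ is at least $\frac14$ for every $s\in[0,1]$. Since $-F\ge0$ on $\R$, the proposition follows.
\end{proof}

The last step is where we need $V\le W$. For $V>W$, the Poisson kernel at height $V/W$ gives the interval $[0,1]$ a weight of only about $W/V$.

We turn to the upper bound. It is stated for a general phase because we will use it again in Section~\ref{S:Curved}.

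\begin{lemma}\label{L:cluster}
Let $\chi\in L^2(\R^m)$ have norm one, let $x_0\in\R^m$, and let $L,M,R>0$. For $\xi$ in the support of $\chi$, suppose that $\Phi(x,\xi)$ is holomorphic near $\{x\in\C^m:|x-x_0|\le3R\}$, is real for real $x$, and satisfies $|\nabla_x\Phi|\le M$. If $x_1,\dots,x_r\in\R^m$ lie within $R$ of $x_0$ and $r\ge C\max\{1,MLR\}^m$, then
$$
\Gr\bigl(\chi(\xi)e^{iL\Phi(x_k,\xi)}\bigr)_{1\le k\le r}\le\exp\bigl(-cr^{\frac d{d-1}}\bigr).
$$
Here $C$ and $c$ depend only on $m$.
\end{lemma}

\begin{proof}
By (G1), we may assume that $\Phi(x_0,\xi)=0$. The function $g(x,\xi)=e^{iL\Phi(x,\xi)}$ is then bounded by $e^{3MLR}$ for $|x-x_0|\le3R$. By Cauchy's estimate, the homogeneous term of degree $n$ in its Taylor series about $x_0$ is at most $3^{-n}e^{3MLR}$ at each $x_k$. Let $D=\lfloor(r/2)^{1/m}\rfloor$. If $C$ is large, the terms of degree $n\ge D$ contribute at most
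$$
\tfrac32\,3^{-D}e^{3MLR}\le e^{-D/2}.
$$
So each of our $r$ unit vectors lies within $e^{-D/2}$ of the span of the functions $\chi(\xi)\partial_x^\alpha g(x_0,\xi)$, $|\alpha|<D$. This span has dimension at most $D^m\le r/2$.

Consider the operator from $\C^r$ to $L^2$ that has these vectors as its columns. Its norm is at most $\sqrt r$, and it is within $\sqrt r\,e^{-D/2}$ of an operator of rank at most $r/2$. Therefore at least $r/2$ of its singular values are at most $\sqrt r\,e^{-D/2}$. The Gram determinant is the product of the squares of the singular values, so it is at most $r^re^{-Dr/2}$. Since $D\sim r^{1/m}$ and $r$ is large, this is at most $\exp(-cr^{1+1/m})$.
\end{proof}

\section{The Kakeya-type bounds}\label{S:Kakeya}

Fix a $(V,W)$-spaced set $\scriptL$ and $\delta\le W^{-1}$. We work with half-open dyadic cubes $Q\subset[0,1)\times\R^m$ of side length $\rho(Q)\ge\delta$. Let $r(Q)$ be the number of tubes $T_\ell$, $\ell\in\scriptL$, that meet $Q$. We say that $Q$ is \emph{heavy} if
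$$
r(Q)\ge C_1\max\{1,VW\rho(Q)\}^m,
$$
where $C_1$ is a large constant depending only on $d$.

\begin{proposition}\label{P:heavy}
If $C_1$ is large enough, then every heavy cube has side length less than $W^{-1}$, and for each dyadic $\rho\ge\delta$,
\begin{equation}\label{E:heavy}
\sum_{Q\ \mathrm{heavy},\ \rho(Q)=\rho}r(Q)^{\frac d{d-1}}\lesssim\rho^{-1}N\log(2V).
\end{equation}
\end{proposition}

\begin{proof}
Let $Q=I\times q$ have side length $\rho$, and let $B_q\subset\R^m$ be the ball of radius $R=(2+\sqrt m)\rho$ with the same center as $q$. If $T_\ell$ meets $Q$, then $\ell(s)\in B_q$ for every $s\in I$, because $|u|\le1$ and $\delta\le\rho$. The first assertion now follows from Lemma~\ref{L:basic}.

Fix $I$ and $s\in I$. The cubes $q$ can be sorted into $O(1)$ classes so that the balls $B_q$ in each class are disjoint. Within a class, different cubes $I\times q$ are met by disjoint sets of tubes. If $I\times q$ is heavy, then Lemma~\ref{L:cluster} applies to the corresponding points $\ell(s)$, with $\Phi(x,\xi)=-x\cdot\xi$, $M=3$, and $L=A^2VW$. Using (G2) in \eqref{E:def Delta}, and then summing over the classes, we obtain
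$$
\sum_{q:\ I\times q\ \mathrm{heavy}}r(I\times q)^{\frac d{d-1}}\lesssim\log\frac1{\Delta(s)}.
$$
We integrate over $s\in I$, sum over $I$, and apply Proposition~\ref{P:Jensen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $\rho$ be the dyadic number with $\delta\le\rho<2\delta$. On a cube $Q$ of side length $\rho$ we have $\mu\le r(Q)$. Thus $Q$ is heavy if $\mu\ge2^mC_1\max\{1,VW\delta\}^m$ at some point of $Q$. Multiplying \eqref{E:heavy} by $\rho^d$ gives \eqref{E:main}. If $VW\delta\le1$, then $\mu\lesssim1$ on the rest of $\R^d$, which contributes $\lesssim\int\mu\sim\delta^mN$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:maximal}]
For each $u\in\Theta$, choose a finite $3V\delta$-separated subset of $\{y:\scriptM f(u,y)>\lambda\}$. Move each chosen $y$ by at most $V\delta$ to a point $y'$ with $X_\delta|f|(u,y')>\lambda$. The resulting $N$ lines $(u,y')$ are $(V,W)$-spaced with $W=(V\delta)^{-1}\ge V$. By H\"older's inequality and Theorem~\ref{T:main},
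$$
\lambda\delta^mN\lesssim\int|f|\mu\lesssim\|f\|_{L^d}\bigl(\delta^mN\log(2V)\bigr)^{\frac{d-1}d}.
$$
So $\delta^mN$ is bounded by the right side of \eqref{E:maximal}. We may therefore take the separated subsets to be maximal, and then the left side of \eqref{E:maximal} is $\lesssim V^{-m}(V\delta)^mN$.
\end{proof}

\section{The sharp incidence bounds}\label{S:Incidence}

In this section we prove Theorem~\ref{T:incidence}. Set
$$
p=\frac{d+1}{d-1}=1+\frac2m,\qquad k=j+2.
$$
Since $j+1=\lceil m/2\rceil$, we have $2\le k\le d$ and
\begin{equation}\label{E:numerology}
\frac k{k-1}\le p,\qquad\frac{2j}m<1.
\end{equation}
We will use the endpoint multilinear Kakeya inequality, which is due to Guth \cite{Guth}, following Bennett, Carbery, and Tao \cite{BCT}. We need the following form.

\begin{theorem}[{\cite[Theorem 1]{CV}}]\label{T:MLK}
Let $2\le k\le d$, and let $\mathcal T$ be a finite family of $\delta$-neighborhoods of lines in $\R^d$, with unit direction vectors $e(T)$. Then
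$$
\int_{\R^d}\Bigl(\sum_{T_1,\dots,T_k\in\mathcal T}\chi_{T_1}\cdots\chi_{T_k}\,|e(T_1)\wedge\dots\wedge e(T_k)|\Bigr)^{\frac1{k-1}}\lesssim\delta^d(\#\mathcal T)^{\frac k{k-1}}.
$$
\end{theorem}

Let $K\ge2$ be a large constant, to be chosen in terms of $d$ and $\eps$. We call a point $z$ \emph{narrow} if there is an affine subspace of $\R^m$ of dimension $j$ whose $K^{-1}$-neighborhood contains the directions $u$ of at least half of the tubes through $z$. Otherwise we call $z$ \emph{broad}. At broad points, the conjectured bound holds for all multiplicities above the mean.

\begin{lemma}\label{L:broad}
Let $G$ be the set of broad points at which $\mu>2^mC_1\max\{1,VW\delta\}^m$. Then
$$
\int_G\mu^p\le C_K\log^2(2V)\,VW\delta^dN,
$$
where $C_K$ depends only on $d$ and $K$.
\end{lemma}

We postpone the proof of the lemma and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{T:incidence}]
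Cover the unit ball of $\R^m$ by a grid of disjoint cubes $\tau$ of diameter $K^{-1}$. Let $\scriptL_\tau$ consist of the lines of $\scriptL$ with $u\in\tau$, and let $\mu_\tau$ be the corresponding multiplicity function. The $K^{-1}$-neighborhood of an affine subspace of dimension $j$ meets at most $C_2K^j$ of these cubes, where $C_2$ depends only on $d$. By \eqref{E:numerology}, we can fix $K$ so that
\begin{equation}\label{E:K}
K^\eps\ge4C_2,\qquad4^p(C_2K^j)^{\frac2m}K^{-1}\le\tfrac12.
\end{equation}
Next we fix $C_0>2^mC_1$ so large that $\mu<C_0$ whenever $V\le K$. This is possible by Lemma~\ref{L:basic}.

We prove \eqref{E:incidence} with $C=2C_K$, for all $V\le K^n$, by induction on $n$. When $V\le K$, the set $\{\mu\ge r_*\}$ is empty. Suppose that $V>K$. By Lemma~\ref{L:broad}, the broad points contribute at most half of the right side of \eqref{E:incidence}.

Let $z$ be a narrow point with $\mu(z)\ge r_*$. At most $C_2K^j$ cubes $\tau$ account for half of $\mu(z)$. Discard those for which $\mu_\tau(z)<\mu(z)/(4C_2K^j)$. The remaining cubes account for at least a quarter of $\mu(z)$, and by \eqref{E:K} each of them satisfies $\mu_\tau(z)\ge K^{-j-\eps}r_*$. H\"older's inequality gives
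\begin{equation}\label{E:narrow}
\mu(z)^p\le4^p(C_2K^j)^{\frac2m}\sum_\tau\mu_\tau(z)^p\,\chi_{\{\mu_\tau\ge K^{-j-\eps}r_*\}}(z).
\end{equation}

Rescale each $\scriptL_\tau$ as in Lemma~\ref{L:basic}(ii). The new parameters are $(V/K,W/K,K\delta)$, and they satisfy the hypotheses of the theorem. Since $j+\eps\le m$, the new threshold is
$$
C_0\max\{K^{-m}(VW\delta)^m,\ K^{-j-\eps}V^{j+\eps}\}\le K^{-j-\eps}r_*.
$$
Thus the inductive hypothesis yields
\begin{align*}
\int_{\{\mu_\tau\ge K^{-j-\eps}r_*\}}\mu_\tau^p&\le K^{-m}\cdot C\log^2(2V)\,K^{-2}VW\,(K\delta)^d\,\#\scriptL_\tau\\
&=K^{-1}C\log^2(2V)\,VW\delta^d\,\#\scriptL_\tau.
\end{align*}
We sum over $\tau$ and use \eqref{E:narrow} and \eqref{E:K}. The narrow points also contribute at most half of the right side of \eqref{E:incidence}, which closes the induction.
\end{proof}

For Lemma~\ref{L:broad}, we enlarge each rich cube until it is only just heavy. At that scale, Proposition~\ref{P:heavy} loses nothing but a logarithm.

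\begin{proof}[Proof of Lemma~\ref{L:broad}]
As in the proof of Theorem~\ref{T:main}, almost every point of $G$ lies in a heavy cube. Let $\scriptQ$ be the collection of maximal heavy cubes that meet $G$. If $Q\in\scriptQ$, then $\rho(Q)<W^{-1}$, so $Q$ has a dyadic parent, and this parent is not heavy. Since $Q$ meets $G$, it follows that
$$
2^mC_1<r(Q)\le C_1\max\{1,2VW\rho(Q)\}^m.
$$
Hence $(VW)^{-1}<\rho(Q)<W^{-1}$ and $r(Q)^{1/m}\lesssim VW\rho(Q)$. Only $O(\log(2V))$ side lengths occur. Applying \eqref{E:heavy} to each of them gives
\begin{equation}\label{E:cutting}
\sum_{Q\in\scriptQ}r(Q)^p\lesssim\sum_{Q\in\scriptQ}VW\rho(Q)\,r(Q)^{\frac d{d-1}}\lesssim\log^2(2V)\,VW\,N.
\end{equation}

Let $z$ be broad. We choose $k$ tubes through $z$ in succession, so that each direction $u_i$, $i\ge2$, is at distance at least $K^{-1}$ from the affine span of the earlier ones. That span has dimension at most $k-2=j$, so there are at least $\mu(z)/2$ choices at each step. For each such $k$-tuple,
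$$
|(1,u_1)\wedge\dots\wedge(1,u_k)|\ge K^{-(k-1)}.
$$
We apply Theorem~\ref{T:MLK} to the $r(Q)$ tubes that meet $Q$ and find that
$$
\int_{G\cap Q}\mu^{\frac k{k-1}}\lesssim K\delta^d\,r(Q)^{\frac k{k-1}}.
$$
Since $\mu\le r(Q)$ on $Q$ and $p\ge k/(k-1)$, the same inequality holds with the exponent $p$ on both sides. Summing over $Q\in\scriptQ$ and using \eqref{E:cutting} proves the lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Furstenberg}]
Take $\eps=\frac12$ and put $\Lambda=VW\delta$. Since $V^{j+1/2}\le V^{m/2}\le\Lambda^m$, we have $r_*\sim\Lambda^m$. By H\"older's inequality and Theorem~\ref{T:incidence},
$$
\lambda\Lambda^m\lesssim\int_E\mu\lesssim\Lambda^m|E|+|E|^{\frac2{d+1}}\bigl(\Lambda^d\log^2(2V)\bigr)^{\frac{d-1}{d+1}}.
$$
The two terms on the right lead to the two terms in the minimum.
\end{proof}

\section{Curved tubes}\label{S:Curved}

It remains to find a substitute for the vectors \eqref{E:def v}.

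\begin{proof}[Proof of Theorem~\ref{T:curved}]
Replacing $\phi$ by $-\phi$ only changes the sign of $y$, so we may assume that the definite matrix in the hypothesis is positive. Both $\phi$ and $\gamma_\ell(s)$ extend holomorphically to a complex neighborhood of the origin. For $\ell=(u,y)$, put
$$
S_\ell(\zeta,\xi)=\phi(\zeta,\gamma_\ell(\zeta);\xi)-\phi(\zeta,\gamma_\ell(\zeta);u)-y\cdot(\xi-u).
$$
By the definition of $\gamma_\ell$, this vanishes to second order at $\xi=u$. Taylor's formula gives $S_\ell=(\xi-u)\cdot P_\ell(\zeta,\xi)(\xi-u)$, where
$$
P_\ell(\zeta,\xi)=\int_0^1(1-t)\,(\partial_\xi^2\phi)\bigl(\zeta,\gamma_\ell(\zeta);u+t(\xi-u)\bigr)\,dt.
$$
The symmetric matrix $P_\ell$ is real for real $\zeta$, and $\partial_\zeta P_\ell$ is positive definite at $(\zeta,\xi,\ell)=0$. Integrating $\partial_\zeta P_\ell$ along a vertical segment, we find $c_0,c_1>0$ such that
\begin{equation}\label{E:ImS}
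\im S_\ell(\zeta,\xi)\ge c_1\im\zeta\,|\xi-u|^2\qquad\text{if }\im\zeta\ge0\text{ and }|\zeta|,|\xi|,|\ell|\le c_0,
\end{equation}
where $\xi$ and $\ell$ are real. We take $c\le c_0/4$.

Let $\chi\ge0$ now be smooth, supported in $\{|\xi|<c_0\}$, positive on $\{|\xi|\le c_0/2\}$, and of norm one in $L^2$. With $b=AW$ and $L=b^2$, define
$$
v_\ell(\zeta)(\xi)=\chi(\xi)\,e^{iL(S_\ell(\zeta,\xi)+y\cdot\xi)},\qquad F(\zeta)=\log\Gr\bigl(v_\ell(\zeta)\bigr)_{\ell\in\scriptL}.
$$
By \eqref{E:ImS}, $F$ is a nonpositive subharmonic function on the closed half-disc $\{|\zeta|\le c_0,\ \im\zeta\ge0\}$. At $\zeta_0=ic_0/2$ we have $v_\ell(\zeta_0)(\xi)=e^{ib(by)\cdot\xi}a_\ell(b\xi-bu)$, where
$$
a_\ell(\eta)=\chi(u+\eta/b)\exp\bigl(i\,\eta\cdot P_\ell(\zeta_0,u+\eta/b)\eta\bigr).
$$
These amplitudes have Gaussian decay by \eqref{E:ImS}, and each derivative of the exponent is $O(1+|\eta|^2)$, uniformly for $b\ge1$. They are also bounded below in modulus on a fixed ball about $\eta=0$. The points $(bu,by)$ are $A$-separated, so Lemma~\ref{L:packets} gives $-F(\zeta_0)\lesssim N\log(2W)$ for a suitable constant $A$. The harmonic measure of the half-disc at $\zeta_0$ dominates a multiple of Lebesgue measure on $[-c,c]$. Therefore
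\begin{equation}\label{E:curved Jensen}
\int_{-c}^c-F(s)\,ds\lesssim N\log(2W).
\end{equation}

Fix a real $s$ with $|s|\le c$. Up to a scalar of modulus one, $v_\ell(s)$ equals $\chi(\xi)e^{iL\phi(s,\gamma_\ell(s);\xi)}$. Tile $\R^m$ by cubes $q$ of side length $\delta$, and let $r(s,q)$ be the number of $\ell\in\scriptL$ for which $\gamma_\ell(s)$ is within $\delta$ of $q$. Then $\mu(s,\cdot)\le r(s,q)$ on $q$. If $c$ is small, Lemma~\ref{L:cluster} applies with $\Phi=\phi(s,\cdot\,;\cdot)$, $R=(1+\sqrt m)\delta$, and $M\lesssim1$, whenever $r(s,q)\ge C\max\{1,W^2\delta\}^m$. We sort the cubes into $O(1)$ classes and use (G2), exactly as in the proof of Proposition~\ref{P:heavy}. This gives
$$
\int_{\{x:\ \mu(s,x)\ge C\max\{1,W^2\delta\}^m\}}\mu(s,x)^{\frac d{d-1}}\,dx\lesssim-\delta^mF(s).
$$
Integrating in $s$ and applying \eqref{E:curved Jensen} completes the proof.
\end{proof}

\end{document}
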